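\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Unique continuation below the critical exponent]{Unique continuation for the
conductivity equation below the critical Sobolev exponent in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove weak unique continuation for $\Div(\gamma\nabla u)=0$ in three dimensions when
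$\log\gamma\in W^{1,p}_\loc$ for some $p>5/2$. Thus Wolff's scale invariant exponent $p=3$,
which is optimal for general drifts, is not optimal for conductivities. More generally, unique
continuation holds for solutions of $|\Delta u|\le W|\nabla u|+V|u|$, with $W\in L^p_\loc$ and
$V\in L^{p/2}_\loc$, that obey the maximum principle. This covers divergence free drifts in
$L^p_\loc$, $p>5/2$, and nonnegative potentials in $L^q_\loc$, $q>5/4$. The proof uses a Carleman
weight with cusps at the places where the coefficients concentrate. The main difficulty is to
control the gradient of this weight, which we do by an argument of $\cos\pi\rho$ type. We also
give an application to the Calder\'on problem with partial data.
\end{abstract}

\maketitle

\section{Introduction}

The voltage $u$ in a body $\Omega\subset\R^n$ with conductivity $\gamma>0$ satisfies
\begin{equation}\label{eq:cond}
  \Div(\gamma\nabla u)=0\quad\text{in}\quad\Omega .
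\end{equation}
The equation has the \emph{(weak) unique continuation property} if a solution on a connected open
set that vanishes on a nonempty open subset vanishes everywhere. This property carries information
from an accessible part of the boundary into the body. It underlies Runge approximation and many
partial data results for the Calder\'on problem.

Here we ask how much Sobolev regularity of $\gamma$ it requires. All functions are real valued.
Dividing \eqref{eq:cond} by $\gamma$ gives $\Delta u+\nabla\log\gamma\cdot\nabla u=0$, which is a
special case of
\begin{equation}\label{eq:ineq}
  |\Delta u|\le W|\nabla u|+V|u|,\qquad W,V\ge0 .
\end{equation}
A solution of \eqref{eq:ineq} is a function $u\in H^1_\loc$ such that $\Delta u\in L^1_\loc$ and
the inequality holds almost everywhere. For \eqref{eq:ineq} the optimal Lebesgue exponents are
known.

\begin{theorem}[Wolff \cite{W92}, Koch and Tataru \cite{KT02}]\label{thm:known}
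Let $n\ge3$.
\begin{enumerate}[(i)]
\item If $W\in L^n_\loc$ and $V\in L^{n/2}_\loc$, then \eqref{eq:ineq} has the unique continuation
property.
\item If $2\le p<n$, then \eqref{eq:ineq} has a nonzero solution in $C_c^\infty(\R^n)$ with $V=0$
and some $W\in L^p$, and also one with $W=0$ and some $V\in L^{p/2}$.
\end{enumerate}
\end{theorem}

Part (i) gives unique continuation for \eqref{eq:cond} when $\log\gamma\in W^{1,n}_\loc$. This is
the scale invariant class, and it is regarded as the critical one. However, as noted in
\cite[Section 1.1]{CJLT1}, the examples in (ii) do not apply directly to drifts of the form
$\nabla\log\gamma$. This leaves the question whether Wolff's exponent is optimal for
conductivities. We show that in three dimensions it is not.

We do not need upper or lower bounds for $\gamma$. By a \emph{weak solution} of \eqref{eq:cond} we
mean a function $u\in W^{1,1}_\loc\cap L^\infty_\loc(\Omega)$ with
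$\gamma|\nabla u|^2\in L^1_\loc(\Omega)$ such that $\int\gamma\nabla u\cdot\nabla\varphi\,dx=0$ for
all compactly supported $\varphi\in W^{1,1}(\Omega)$ with $\gamma|\nabla\varphi|^2\in L^1(\Omega)$.
If $\gamma$ is uniformly elliptic, that is, $\gamma,1/\gamma\in L^\infty$, these are the usual
$H^1_\loc$ solutions, since the latter are locally bounded.

\begin{theorem}\label{thm:cond}
Let $\Omega\subset\R^3$ be open and connected, and let $\log\gamma\in W^{1,p}_\loc(\Omega)$ with
$p>5/2$. A weak solution of \eqref{eq:cond} that vanishes on a nonempty open set vanishes in
$\Omega$.
\end{theorem}

What separates \eqref{eq:cond} from the examples in Theorem~\ref{thm:known}~(ii) is the maximum
principle
\begin{equation}\label{eq:mp}
  \norm{u}_{L^\infty(B)}\le\norm{u}_{L^\infty(\partial B)}
  \quad\text{for every ball $B$ with }\overline B\subset\Omega,
\end{equation}
where the right hand side refers to the trace of $u$. No other structure is needed.

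\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^3$ be open and connected, $p>5/2$, $W\in L^p_\loc(\Omega)$ and
$V\in L^{p/2}_\loc(\Omega)$. If a solution of \eqref{eq:ineq} satisfies \eqref{eq:mp} and vanishes
on a nonempty open set, then it vanishes in $\Omega$.
\end{theorem}

\begin{corollary}\label{cor:drift}
Let $\Omega$ and $p$ be as in Theorem~\ref{thm:main}. Let $a\in L^p_\loc(\Omega;\R^3)$ be
divergence free and let $0\le V\in L^{p/2}_\loc(\Omega)$. Then the $H^1_\loc$ solutions of
$-\Delta u+a\cdot\nabla u+Vu=0$ have the unique continuation property.
\end{corollary}

In the next statement $\Lambda_\gamma\colon H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$ is
the Dirichlet-to-Neumann map of \eqref{eq:cond}.

\begin{corollary}\label{cor:calderon}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain with connected boundary, and let
$\Gamma_1,\Gamma_2\subset\partial\Omega$ be nonempty open sets, possibly disjoint. Let
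$\gamma_1,\gamma_2\in W^{1,p}(\Omega)$, $p>5/2$, be uniformly elliptic and equal near
$\partial\Omega$. If $\Lambda_{\gamma_1}f|_{\Gamma_2}=\Lambda_{\gamma_2}f|_{\Gamma_2}$ for all
$f\in H^{1/2}(\partial\Omega)$ supported in $\Gamma_1$, then $\gamma_1=\gamma_2$.
\end{corollary}

\begin{remark}
By Theorem~\ref{thm:known}~(ii), assumption \eqref{eq:mp} cannot be dropped from
Theorem~\ref{thm:main} for any $p<3$. We do not know whether $5/2$ is the optimal exponent, and we
do not treat dimensions $n\ge4$.
\end{remark}

After a review of related work, Section~\ref{sec:prelim} collects two local estimates. In
Section~\ref{sec:contact} we show that the coefficients must be large near a point where a suitable
quadratic weight touches a solution. The global weight is constructed in Section~\ref{sec:proofs},
where the results above are proved.

\subsection{On earlier work}

We mention only the results closest to ours, and the origins of the tools that we use.

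\subsubsection{Unique continuation with rough coefficients}
Jerison and Kenig \cite{JK85} proved strong unique continuation for $V\in L^{n/2}_\loc$, and Sawyer
\cite{S84} treated potentials of Kato type in three dimensions. Wolff \cite{W92} reached
$W\in L^n_\loc$ by choosing the Carleman weight according to the solution. Koch and Tataru
\cite{KT01} extended this circle of ideas to variable coefficients and strong unique continuation.
All of these hypotheses are at least scale invariant: the size of the lower order terms does not
grow when a small ball is rescaled to unit size. For $p<n$ it can grow.

For \eqref{eq:cond} in the plane, uniform ellipticity suffices \cite{AM94}. In higher dimensions
unique continuation fails for H\"older continuous matrix coefficients \cite{M74}. Liu \cite{L26}
recently proved strong unique continuation for scalar conductivities in $C^{0,1/2}$. In three
dimensions this class contains $W^{1,p}$ only for $p\ge6$. The conductivities in
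Theorem~\ref{thm:cond} can be unbounded on every open set.

\subsubsection{The Calder\'on problem for Sobolev conductivities}
Uniqueness from full data for uniformly elliptic $W^{1,n}$ conductivities is due to Haberman
\cite{H15} for $n=3,4$ and to Chen, Jiang, Liu and Tao \cite{CJLT1} for $n\ge5$. The latter authors
then proved it in $W^{1,2}$ \cite{CJLT2}, while it fails in $W^{1,p}$ for $p<2$ \cite{N26}. The
passage from partial to full data for coefficients known near the boundary goes back to Ammari and
Uhlmann \cite{AU04}; see \cite{L26} for H\"older conductivities. It requires unique continuation
near the boundary, which Theorem~\ref{thm:cond} provides below $W^{1,3}$.

\subsubsection{Sources of the method}
Carleman weights adapted to the coefficients are used in \cite{KT01}, and weights with many
singular points are used on surfaces by Donnelly and Fefferman \cite{DF90}. Our weights are
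$2$-plurisubharmonic in the sense of Harvey and Lawson \cite{HL13}. Lemma~\ref{lem:carleman}
combines H\"ormander's commutator argument \cite[Chapter 28]{Ho85} with the fact, exploited for
instance in \cite{HT13}, that the characteristic set of the conjugated Laplacian has codimension
two. Applying the maximum principle on a well chosen sphere is standard for weakly monotone
functions \cite{Ma94}. Smoothing at the scale of the inverse Carleman parameter is applied to the
coefficient in \cite{L26}; we apply it to the solution. The integration leading to
\eqref{eq:wiman} is the device behind the $\cos\pi\rho$ theorem of Wiman and Valiron, see
\cite[Chapter 6]{Ha89}.

\section{Preliminaries}\label{sec:prelim}

From now on $n=3$. We write $B(x,r)$ for an open ball and $B_r=B(0,r)$. Since the local Lebesgue
spaces are nested, we may and do assume that
\begin{equation}\label{eq:p}
  5/2<p\le 18/7 .
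\end{equation}
Constants $C,c>0$ may depend on $p$ and may change from line to line.

\subsection{Admissible pairs}
We call $(u,b)$ \emph{admissible} in an open set $U$ if $0\le b\in L^p_\loc(U)$, the function $u$
is a solution of
\begin{equation}\label{eq:b}
  |\Delta u|\le b|\nabla u|+b^2|u|\quad\text{in}\quad U,
\end{equation}
and \eqref{eq:mp} holds in $U$. In Theorem~\ref{thm:main} we can take $b=W+V^{1/2}$.

If $(u,b)$ is admissible, so is $(\alpha u(x_0+\rho\,\cdot),\rho\,b(x_0+\rho\,\cdot))$ for
$\alpha\in\R$ and $\rho>0$. Admissibility is also preserved by the inversion $\iota(x)=x/|x|^2$,
away from the origin. Indeed, $\iota$ maps closed balls not containing the origin to closed balls,
and $\tilde u=u\circ\iota$ satisfies
\[
  |\nabla\tilde u|=|x|^{-2}|\nabla u|\circ\iota,\qquad
  \Delta\tilde u=|x|^{-4}(\Delta u)\circ\iota+2|x|^{-2}x\cdot\nabla\tilde u .
\]
Hence $(\tilde u,\,|x|^{-2}b\circ\iota+2|x|^{-1})$ is admissible.

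If $u\in H^1_\loc$ and $\Delta u\in L^1_\loc$, then
$\int\nabla u\cdot\nabla\varphi=-\int\varphi\Delta u$ for every bounded, compactly supported
$\varphi\in H^1$. This follows by mollifying $\varphi$, and we use it without comment.

\subsection{Mollification of solutions}
Fix a radial function $0\le\eta\in C_c^\infty(B_1)$ with integral one. For $r>0$ put
\[
  u_r=u*\big(r^{-3}\eta(\cdot/r)\big),\qquad
  S_r(x)=\norm{u}_{L^\infty(B(x,4r))},\qquad
  \varepsilon_r(x)=r^{1-3/p}\norm{b}_{L^p(B(x,4r))} .
\]

\begin{lemma}\label{lem:moll}
Let $(u,b)$ be admissible in $U$. Then $u\in L^\infty_\loc(U)$. If $\overline{B(x,4r)}\subset U$
and $\varepsilon_r(x)\le1$, then
\begin{align}
  \norm{u}_{L^\infty(B(x,r))}&\le\sup_{B(x,2r)}|u_r|+C\varepsilon_r(x)S_r(x),\label{eq:moll1}\\
  |\Delta u_r(x)|&\le Cr^{-2}\varepsilon_r(x)S_r(x).\label{eq:moll2}
\end{align}
\end{lemma}

\begin{proof}
By scaling we may take $x=0$, $r=1$ and $\overline{B_4}\subset U$. Let $f=\Delta u$ and $q=30/29$.
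Since $b\in L^{5/2}$, $\nabla u\in L^2$ and $u\in L^6$ in $B_3$, we have $f\in L^q(B_3)$ by
\eqref{eq:b}.

Let $N(x)=(4\pi|x|)^{-1}$ and $N_0=N-N*\eta$. By Newton's theorem $0\le N_0\le N$ and $N_0$ is
supported in $B_1$. Moreover $-\Delta N_0=\delta_0-\eta$, so $u-u_1=-N_0*f$ in $B_2$. Thus
\begin{equation}\label{eq:pointwise}
  |u|\le|u_1|+F\quad\text{a.e. in }B_2,\qquad F(x)=\int_{B_3}\frac{|f(y)|}{|x-y|}\,dy .
\end{equation}
The exponent conjugate to $q$ is $q'=30$. For $|x|=t\in(1,2)$ and $0<\sigma<3$,
\[
  \int_{\partial B_\sigma}|x-y|^{-q'}\,dS(y)
  =\frac{2\pi\sigma}{t}\int_{|t-\sigma|}^{t+\sigma}s^{1-q'}\,ds\le C|t-\sigma|^{2-q'} .
\]
H\"older's inequality on each sphere therefore gives
\[
  \sup_{\partial B_t}F\le C\int_0^3|t-\sigma|^{2/q'-1}\norm{f}_{L^q(\partial B_\sigma)}\,d\sigma .
\]
The integral of the right hand side over $t\in(1,2)$ is at most $C\norm{f}_{L^q(B_3)}$. For almost
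every $t$ the trace of $u$ on $\partial B_t$ satisfies \eqref{eq:pointwise}. Applying
\eqref{eq:mp} on $B_t$ for a suitable $t$, we obtain
\begin{equation}\label{eq:sup}
  \norm{u}_{L^\infty(B_1)}\le\sup_{B_2}|u_1|+C\norm{f}_{L^q(B_3)} .
\end{equation}
In particular $u$ is locally bounded.

Now suppose that $\varepsilon=\varepsilon_1(0)\le1$, and put $S=S_1(0)$. Take
$\zeta\in C_c^\infty(B_4)$ equal to one on $B_3$. Testing with $\zeta^2u$ and using \eqref{eq:b}
and Young's inequality, we get
\[
  \int\zeta^2|\nabla u|^2\le C\int u^2\big(|\nabla\zeta|^2+\zeta^2b^2\big)\le CS^2 .
\]
Hence $\norm{f}_{L^q(B_3)}\le C(\varepsilon+\varepsilon^2)S\le C\varepsilon S$. With
\eqref{eq:sup} this proves \eqref{eq:moll1}, and \eqref{eq:moll2} follows from
$\Delta u_1=f*\eta$.
\end{proof}

As we do not assume that $u$ is continuous, we work with
\[
  u^*(x)=\lim_{r\downarrow0}\norm{u}_{L^\infty(B(x,r))} .
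\]
This function is finite and upper semicontinuous, and $|u|\le u^*$ almost everywhere. If $u^*<c$
on a sphere, then $|u|\le c$ almost everywhere near that sphere. So \eqref{eq:mp} implies
\begin{equation}\label{eq:mpstar}
  u^*(x)\le\max_{\partial B(x,t)}u^*\quad\text{whenever }\overline{B(x,t)}\subset U .
\end{equation}

\subsection{A Carleman estimate for quadratic weights}
For $0<\theta\le1$ let $\mathcal Q_\theta$ be the set of symmetric $3\times3$ matrices $Q$ with
operator norm at most $1/\theta$ such that
\[
  Qe\cdot e+Qe'\cdot e'\ge\theta\quad\text{for all orthonormal pairs }e,e'.
\]
Such a matrix may have one negative eigenvalue. We write
\[
  \psi_{k,Q}(x)=k\cdot x+\tfrac12Qx\cdot x,\qquad k\in\R^3 .
\]

\begin{lemma}\label{lem:carleman}
There is $C_\theta\ge2$ with the following property. If $Q\in\mathcal Q_\theta$, $L\ge1$,
$\lambda=|k|\ge C_\theta L$ and $\psi=\psi_{k,Q}$, then
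\[
  \norm{e^\psi w}_{L^\infty}\le C_\theta L\Big(\frac{\log\lambda}{\lambda}\Big)^{1/2}
  \norm{e^\psi\Delta w}_{L^2}\quad\text{for all }w\in C_c^\infty(B_L).
\]
\end{lemma}

\begin{proof}
In this proof constants depend on $\theta$, and $\norm{\cdot}$ is the $L^2$ norm. Put $v=e^\psi w$.
Then $e^\psi\Delta w=Pv$, where $P=P_++P_-$ and
\[
  P_+=\Delta+|\nabla\psi|^2,\qquad P_-=-2\nabla\psi\cdot\nabla-\tr Q .
\]
Integration by parts gives
\begin{equation}\label{eq:comm}
  \norm{Pv}^2=\norm{P_+v}^2+\norm{P_-v}^2+4\mathcal I,\qquad
  \mathcal I=\int Q\nabla v\cdot\nabla v+(Q\nabla\psi\cdot\nabla\psi)v^2 .
\end{equation}
Set $\nu=k/\lambda$, $\mu=Q\nu\cdot\nu$, and
\[
  X^2=\norm{\nabla v}^2+\lambda^2\norm v^2,\qquad Y=\norm{\nabla v}^2-\lambda^2\norm v^2 .
\]
On $B_L$ we have $|\nabla\psi-k|\le CL$. Pairing $P_+v$ with $v$, and using the formula for $P_-$,
we find
\begin{equation}\label{eq:errors}
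  |Y|+X\norm{\nu\cdot\nabla v}
  \le\lambda^{-1}X\big(\norm{P_+v}+\norm{P_-v}\big)+CL\lambda^{-1}X^2 .
\end{equation}
The form $Q\xi\cdot\xi+(\mu-\theta)|\xi|^2$ is nonnegative on $\nu^\perp$. Hence it is at least
$-C|\xi||\nu\cdot\xi|$ on $\R^3$. Also $Q\nabla\psi\cdot\nabla\psi\ge\mu\lambda^2-CL\lambda$ on
$B_L$. It follows that
\[
  \mathcal I\ge\theta\norm{\nabla v}^2-\mu Y-CX\norm{\nu\cdot\nabla v}-CL\lambda^{-1}X^2 .
\]
Since $\norm{\nabla v}^2=(X^2+Y)/2$, we can insert \eqref{eq:errors} and absorb the errors in
\eqref{eq:comm} when $\lambda/L$ is large. This gives $\theta X^2\le\norm{Pv}^2$.

Let $P_0=\Delta-2k\cdot\nabla+\lambda^2$. Then $\norm{(P-P_0)v}\le CLX$, and so
\begin{equation}\label{eq:flat}
  \norm{P_0v}+\lambda\norm v\le CL\norm{Pv} .
\end{equation}
The symbol of $P_0$ is $\lambda^2s(\xi/\lambda)$, where $s(\xi)=1-|\xi|^2-2i\nu\cdot\xi$. For
$|\xi|\le2$ the modulus $|s(\xi)|$ is comparable to the distance from $\xi$ to the unit circle of
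$\nu^\perp$. For $|\xi|\ge2$ it is comparable to $|\xi|^2$. Therefore
\[
  \int_{\R^3}\frac{d\xi}{(\lambda^2|s(\xi/\lambda)|+\lambda)^2}
  =\frac1\lambda\int_{\R^3}\frac{d\xi}{(|s(\xi)|+\lambda^{-1})^2}
  \le C\,\frac{\log\lambda}{\lambda} .
\]
The claim follows from $\norm v_{L^\infty}\le C\norm{\hat v}_{L^1}$, the Cauchy--Schwarz
inequality and \eqref{eq:flat}.
\end{proof}

\section{Contact with quadratic weights}\label{sec:contact}

We now show that $e^{\psi_{k,Q}}u^*$ can be maximal at the centre of a large ball only if $b$ is
not too small in that ball. No lower bound for $|k|$ is assumed. This matters because the weight in
Section~\ref{sec:proofs} has critical points.

\begin{proposition}\label{prop:contact}
For every $\theta\in(0,1]$ there is $R_\theta$ with the following property. Let $R\ge R_\theta$,
$R\le K\le\exp(R^{1/2})$, $|k|\le K$ and $Q\in\mathcal Q_\theta$. Suppose that $(u,b)$ is
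admissible in $B_R$ and
\[
  u^*(0)=1,\qquad u^*\le e^{-\psi_{k,Q}}\quad\text{in }B_R .
\]
Then $\norm b_{L^p(B_R)}\ge R^{-2}K^{-1/2}$.
\end{proposition}

\begin{proof}
Constants depend only on $\theta$ and $p$. We assume that $\norm b_{L^p(B_R)}<R^{-2}K^{-1/2}$ and
derive a contradiction for large $R$.

\emph{Step 1: moving to a point of large frequency.} The largest eigenvalue of $Q$ is at least
$\theta/2$. Let $e$ be a corresponding unit eigenvector with $k\cdot e\ge0$. Put
$\ell=\theta R/64$ and
\[
  \psi_1(x)=\psi_{k,Q}(x)+\ell\,e\cdot x-\tfrac{\theta}{16}|x|^2 .
\]
The function $\exp(\psi_1)u^*$ equals one at the origin and is at most
$\exp(\ell\,e\cdot x-\theta|x|^2/16)$. Hence it attains its maximum over $B_R$ at a point $z$ with
$|z|\le R/4$ and $e\cdot z\ge0$. Let
\[
  k_1=\nabla\psi_1(z)=k+\ell e+(Q-\tfrac\theta8I)z,\qquad\lambda=|k_1| .
\]
Then $k_1\cdot e\ge\ell$, so
\begin{equation}\label{eq:lambda}
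  \theta R/64\le\lambda\le CK .
\end{equation}
Replace $(u,b)$ by $(u(z+\cdot)/u^*(z),\,b(z+\cdot))$. Put
$Q_1=Q-\frac\theta4I\in\mathcal Q_{\theta/2}$ and $\psi=\psi_{k_1,Q_1}$. The maximality of $z$ says
that
\begin{equation}\label{eq:gauss}
  u^*(0)=1,\qquad u^*(x)\le\exp\big(-\psi(x)-\theta|x|^2/16\big)\quad\text{in }B_{R/2} .
\end{equation}

\emph{Step 2: the Carleman estimate.} Let $L=R^{1/2}$ and $r=1/\lambda$. For large $R$ we have
$\lambda\ge C_{\theta/2}L$ by \eqref{eq:lambda}, and the gradients of $\psi$ and of
$\psi+\theta|x|^2/16$ are at most $2\lambda$ on $B_{2L}$. Thus \eqref{eq:gauss} gives
\begin{equation}\label{eq:S}
  \exp(\psi(x))\,S_r(x)\le C\exp(-\theta|x|^2/16),\qquad x\in B_L .
\end{equation}
Write $\delta=\norm b_{L^p(B_{R/2})}$, so that $\delta<R^{-2}K^{-1/2}$. Since $0<3/p-1<1/2$, we
have $\varepsilon_r\le\lambda^{1/2}\delta\le CR^{-2}\le1$ on $B_L$. By H\"older's inequality and
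Fubini's theorem,
\begin{equation}\label{eq:eps}
  \norm{\varepsilon_r}_{L^2(B_L)}\le CL^{1/2}\norm{\varepsilon_r}_{L^p(B_L)}
  \le CL^{1/2}r\delta .
\end{equation}

Choose $\chi\in C_c^\infty(B_L)$ equal to one on $B_{L/2}$, with
$|\chi|+|\nabla\chi|+|\Delta\chi|\le C$, and put $w=\chi u_r$. By \eqref{eq:moll1} at $x=0$, we
have $\sup_{B_{2r}}|u_r|\ge1-CR^{-2}\ge1/2$. Hence $\norm{\exp(\psi)w}_{L^\infty}\ge c$.

On the other hand $|u_r|+r|\nabla u_r|\le CS_r$, and the derivatives of $\chi$ are supported in
$\{|x|\ge L/2\}$. So \eqref{eq:moll2}, \eqref{eq:S} and \eqref{eq:eps} give
\[
  \norm{\exp(\psi)\Delta w}_{L^2}
  \le C\lambda L^{1/2}\delta+C\lambda L^{3/2}\exp(-\theta R/64) .
\]
We apply Lemma~\ref{lem:carleman} and use $\lambda\log\lambda\le CKR^{1/2}$ and
$K\le\exp(R^{1/2})$. This yields
\[
  c\le CRK^{1/2}\delta+CR^{3/2}K^{1/2}\exp(-\theta R/64)
  \le\frac CR+CR^{3/2}\exp\Big(\frac{R^{1/2}}2-\frac{\theta R}{64}\Big),
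\]
which is false for large $R$.
\end{proof}

\section{Construction of the weight and proofs of the main results}\label{sec:proofs}

We first describe the argument. We add to a convex weight of size $\tau$ fewer than $\tau$ cusps,
placed so that every ball in which $b^p$ has mass slightly more than $1/\tau$ lies near a cusp. We
then consider a maximum point of the weighted solution. The maximum principle keeps this point at
distance at least about $\tau^{-2}$ from the cusps. Proposition~\ref{prop:contact} then produces a
ball, much smaller than its distance to the cusps, in which $b^p$ has mass at least about
$\tau^{-2(3-p)}$. This is impossible if $2(3-p)<1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to prove the following claim.
\begin{quote}
If $(u,b)$ is admissible in $\{|x|>1/4\}$ and $u=0$ in $\{|x|>1\}$, then $u=0$ in $\{|x|>1/2\}$.
\end{quote}
Indeed, by scaling and inversion the claim shows that a solution vanishing in $B(x,r)$ vanishes in
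$B(x,2r)$, provided that $B(x,4r)\subset\Omega$. By iteration, a solution vanishing near $x$
vanishes in $B(x,\frac12\dist(x,\partial\Omega))$. The set of points near which $u$ vanishes is
then both open and closed in $\Omega$.

Suppose that the claim is false, so that $u^*(y_0)>0$ for some $y_0$ with $1/2<|y_0|\le1$. Let
$A=\{1/2\le|x|\le2\}$. For a large parameter $\tau$ put
\[
  \beta=\frac{2p-5}{20}\in\Big(0,\frac16\Big),\qquad R=\tau^\beta,\qquad M=R^7 .
\]
Constants may depend on $u,b,y_0$ and $p$, but not on $\tau$.

\emph{Step 1: the weight.} Call a closed ball $D$ of radius at most one \emph{heavy} if
\[
  \int_{D\cap A}b^p\,dx\ge R^8/\tau .
\]
The radii of heavy balls have a positive lower bound, because $b^p\in L^1(A)$. Choose heavy balls
$D_1,D_2,\dots$ successively. Each $D_j$ is taken disjoint from the previous ones, with radius at
most twice the infimum of the radii of all heavy balls with this property. The process stops after
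$J\le C\tau R^{-8}$ steps. Let $x_1,\dots,x_J\in\overline{B_3}$ be the centres. A heavy ball of
radius $r$ meets some $D_j$, and the first such $D_j$ has radius at most $2r$. Hence
\begin{equation}\label{eq:net}
  \overline{B(x,r)}\text{ heavy}\quad\Longrightarrow\quad\min_j|x-x_j|\le3r .
\end{equation}
If $J=0$, then sums over $j$ are zero and minima are $+\infty$. Define
\[
  \phi(x)=\tau|x|^2+M\sum_{j=1}^J|x-x_j|^\beta .
\]
On $A$ we have $0\le\phi-\tau|x|^2\le CMJ\le C\tau/R$.

The upper semicontinuous function $e^\phi u^*$ attains its maximum over $A$ at a point $x_0$, and
$u^*(x_0)>0$, $|x_0|\le1$. Comparison with $y_0$ gives
$\tau|x_0|^2\ge\tau|y_0|^2-C\tau/R-C$. So there is $t_0>0$, independent of $\tau$, such that
$\overline{B(x_0,t_0)}\subset A$ for large $\tau$. Put
\[
  d_j=|x_0-x_j|,\qquad d=\min_jd_j .
\]

\emph{Step 2: the distance to the cusps.} Let $0<t\le t_0$. By \eqref{eq:mpstar} there is a point
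$x\in\partial B(x_0,t)$ with $u^*(x)\ge u^*(x_0)$, and therefore $\phi(x)\le\phi(x_0)$. Since
$|x|^2\ge|x_0|^2-2t$ and $|x-x_j|\ge|d_j-t|$, we get
\begin{equation}\label{eq:escape}
  M\sum_j\big(|d_j-t|^\beta-d_j^\beta\big)\le2\tau t,\qquad0<t\le t_0 .
\end{equation}
Dividing by $t$ and letting $t\to0$ shows that $d>0$. For $t>t_0$ the left hand side of
\eqref{eq:escape} is at most $MJt^\beta\le C\tau t^\beta$. We multiply by $t^{-3/2}$ and integrate
over $(0,\infty)$ to obtain
\[
  c_\beta M\sum_jd_j^{\beta-1/2}\le C\tau,\qquad
  c_\beta=\int_0^\infty\big(|1-t|^\beta-1\big)t^{-3/2}\,dt .
\]
The constant $c_\beta$ is positive. Indeed $s^\beta-1>\beta\log s$ for positive $s\ne1$, and the
substitution $t=y^{-2}$ gives
\[
  \int_0^\infty\frac{\log|1-t|}{t^{3/2}}\,dt
  =2\Big[(y-1)\log|y-1|+(y+1)\log(y+1)-2y\log y\Big]_0^\infty=0 .
\]
We conclude that
\begin{equation}\label{eq:wiman}
  M\sum_jd_j^{\beta-1/2}\le C\tau .
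\end{equation}
In particular $d^{\beta-1/2}\le\tau$ for large $\tau$. Since $2/(1-2\beta)\le2+6\beta\le3$,
\begin{equation}\label{eq:d}
  d\ge\tau^{-2}R^{-6}\ge\tau^{-3} .
\end{equation}

\emph{Step 3: the local scale.} Define
\[
  \kappa=\tau+M\sum_jd_j^{\beta-2},\qquad\rho=\kappa^{-1/2} .
\]
By \eqref{eq:wiman} and \eqref{eq:d} we have $\kappa\le\tau+C\tau d^{-3/2}\le C\tau^4R^9$. Also
$\kappa\ge Md^{\beta-2}\ge R^4d^{-2}$, because $d^\beta\ge R^{-3}$. Hence, for large $\tau$,
\begin{equation}\label{eq:rho}
  \tau^{-2}R^{-5}\le\rho\le\tau^{-1/2},\qquad d\ge R^2\rho .
\end{equation}
In particular $R\rho\le\min(t_0,d/2)$. As
$\beta-1=\frac23(\beta-\frac12)+\frac13(\beta-2)$, H\"older's inequality and \eqref{eq:wiman} give
\[
  |\nabla\phi(x_0)|\le2\tau+M\sum_jd_j^{\beta-1}\le C\tau^{2/3}\kappa^{1/3} .
\]
Thus $k=\rho\nabla\phi(x_0)$ satisfies $|k|\le C(\tau^2\rho)^{1/3}$. We put
\[
  K=R^3(\tau^2\rho)^{1/3} .
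\]
For large $\tau$ we have $|k|\le K$, and \eqref{eq:rho} gives
$R\le K\le R^3\tau^{1/2}\le\exp(R^{1/2})$.

The Hessian of $|x|^\beta$ is $\beta|x|^{\beta-2}\big(I-(2-\beta)|x|^{-2}x\otimes x\big)$. Its
trace on any plane is at least $\beta^2|x|^{\beta-2}$. So the matrix $H=\rho^2\nabla^2\phi(x_0)$
has norm at most $2$, and its trace on any plane is at least $\beta^2$. Consequently
\[
  Q=H-\tfrac14\beta^2I\in\mathcal Q_\theta,\qquad\theta=\beta^2/2 .
\]
On $B(x_0,R\rho)$ we have $|\nabla^3\phi|\le CM\sum_jd_j^{\beta-3}\le C\kappa/d$. By Taylor's
formula and \eqref{eq:rho}, for $|y|\le R$ and large $\tau$,
\begin{equation}\label{eq:taylor}
  \phi(x_0+\rho y)-\phi(x_0)\ge\psi_{k,H}(y)-CR^{-2}|y|^3\ge\psi_{k,Q}(y) .
\end{equation}

\emph{Step 4: a heavy ball far from the cusps.} By \eqref{eq:taylor} and the maximality of $x_0$,
the pair
\[
  \big(u(x_0+\rho\,\cdot)/u^*(x_0),\ \rho\,b(x_0+\rho\,\cdot)\big)
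\]
satisfies the hypotheses of Proposition~\ref{prop:contact} for large $\tau$. Therefore
\[
  \norm b_{L^p(B(x_0,R\rho))}\ge\rho^{3/p-1}R^{-2}K^{-1/2}
  =R^{-7/2}\tau^{-1/3}\rho^{3/p-7/6} .
\]
By \eqref{eq:p} we have $0\le3/p-7/6<1/30$. The lower bound for $\rho$ in \eqref{eq:rho} shows
that the right hand side is at least $R^{-4}\tau^{2-6/p}$. Since $p\le3$ and
$\tau^{2p-5}=R^{20}$, it follows that
\[
  \int_{B(x_0,R\rho)}b^p\,dx\ge R^{-12}\tau^{2p-6}=R^8/\tau .
\]
So the ball $\overline{B(x_0,R\rho)}\subset A$ is heavy, and \eqref{eq:net} gives $d\le3R\rho$.
For $R>3$ this contradicts \eqref{eq:rho}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
We check the hypotheses of Theorem~\ref{thm:main}. Let $a=\nabla\log\gamma$. For $m\ge1$ put
\[
  g_m=\min(1/\gamma,m),\qquad\omega_m=\gamma g_m=\min(1,m\gamma),\qquad E_m=\{\gamma>1/m\} .
\]
Since $g_m$ is a bounded Lipschitz function of $\log\gamma$, the chain rule gives
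$\nabla g_m=-\gamma^{-1}a\mathbf 1_{E_m}$. Let $\zeta\in C_c^\infty(\Omega)$, and let $\varphi$ be
either $\zeta$ or $\zeta^2u$. We have $\gamma g_m^2\le\min(m,m^2\gamma)$ and
$\gamma|\nabla g_m|^2\le m|a|^2$. Hence $g_m\varphi$ is a valid test function, and
\begin{equation}\label{eq:trunc}
  \int\omega_m\nabla u\cdot\nabla\varphi\,dx=\int_{E_m}\varphi\,a\cdot\nabla u\,dx .
\end{equation}
Take $\varphi=\zeta^2u$. Since $\mathbf 1_{E_m}\le\omega_m\le1$, Young's inequality gives
\[
  \int\omega_m\zeta^2|\nabla u|^2\,dx\le C\int u^2\big(|\nabla\zeta|^2+\zeta^2|a|^2\big)\,dx
\]
with $C$ independent of $m$. Letting $m\to\infty$ shows that $u\in H^1_\loc(\Omega)$. Next take
$\varphi=\zeta$ in \eqref{eq:trunc} and let $m\to\infty$. This gives $\Delta u=-a\cdot\nabla u$,
so \eqref{eq:ineq} holds with $W=|a|$ and $V=0$.

Finally, suppose that $\overline B\subset\Omega$ and $|u|\le t$ on $\partial B$. Then
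$w=(\pm u-t)_+\mathbf 1_B$ is a valid test function, and it gives $\int\gamma|\nabla w|^2=0$. Hence
$w=0$, which proves \eqref{eq:mp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:drift}]
The functions $a\cdot\nabla u$ and $Vu$ are locally integrable, so only \eqref{eq:mp} has to be
checked. Suppose that $\overline B\subset\Omega$ and $|u|\le t$ on $\partial B$. Put
$w=(u-t)_+\mathbf 1_B$, $T(s)=\min(s,1)$ and $\Phi(s)=\int_0^sT$. Testing the equation with $T(w)$
gives
\[
  \int|\nabla T(w)|^2\,dx+\int a\cdot\nabla\Phi(w)\,dx+\int VuT(w)\,dx=0 .
\]
The second term vanishes, because $\Phi(w)\in H^1$ has compact support and $a\in L^2_\loc$ is
divergence free. The third term is nonnegative. Hence $w=0$. The same argument applies to $-u$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:calderon}]
Let $G$ be an open neighbourhood of $\partial\Omega$ such that $\gamma_1=\gamma_2$ in
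$G\cap\Omega$. Since $\partial\Omega$ is connected and Lipschitz, we can take $G$ to be a union of
small coordinate cylinders for which $G\cap\Omega$ is connected. By Sobolev extension and
truncation, we extend $\gamma_1$ to a uniformly elliptic function in $W^{1,p}_\loc(\R^3)$.

Put $\mathcal D=\Lambda_{\gamma_1}-\Lambda_{\gamma_2}$. We claim that if $\mathcal Df$ vanishes on
a nonempty open set $\Gamma\subset\partial\Omega$, then $\mathcal Df=0$. Let
$w\in H^1_0(\Omega)$ be the difference of the solutions for $\gamma_1$ and $\gamma_2$ with boundary
value $f$, extended by zero. Then
\begin{equation}\label{eq:dn}
  \int\gamma_1\nabla w\cdot\nabla\zeta\,dx
  =\langle\mathcal Df,\zeta|_{\partial\Omega}\rangle,\qquad\zeta\in C_c^\infty(G) .
\end{equation}
Let $B\subset G$ be a ball centred on $\Gamma$ with $B\cap\partial\Omega\subset\Gamma$. By
\eqref{eq:dn}, $w$ is a weak solution in the connected open set $(G\cap\Omega)\cup B$, and it
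vanishes in $B\setminus\overline\Omega$. Theorem~\ref{thm:cond} gives $w=0$ in $G$. Now
\eqref{eq:dn} proves the claim.

The claim with $\Gamma=\Gamma_2$ shows that $\mathcal Df=0$ for all $f$ supported in $\Gamma_1$.
Since $\mathcal D$ is symmetric, $\mathcal Dg$ vanishes on $\Gamma_1$ for every
$g\in H^{1/2}(\partial\Omega)$. The claim with $\Gamma=\Gamma_1$ then gives $\mathcal D=0$. We
conclude by \cite[Theorem 1.4]{CJLT2}, which states that two uniformly elliptic $W^{1,2}$
conductivities on a bounded Lipschitz domain in $\R^n$, $n\ge3$, coincide if their full
Dirichlet-to-Neumann maps are equal.
\end{proof}

\begin{thebibliography}{CJLT26b}

\bibitem[AM94]{AM94} G.~Alessandrini and R.~Magnanini. Elliptic equations in divergence form,
geometric critical points of solutions, and Stekloff eigenfunctions. \emph{SIAM J. Math. Anal.},
25:1259--1268, 1994.

\bibitem[AU04]{AU04} H.~Ammari and G.~Uhlmann. Reconstruction of the potential from partial Cauchy
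data for the Schr\"odinger equation. \emph{Indiana Univ. Math. J.}, 53:169--183, 2004.

\bibitem[CJLT26a]{CJLT1} L.~Chen, Y.~Jiang, H.~Liu, and L.~Tao. Determining $W^{1,n}$
conductivities for Calder\'on's problem in $\R^n$. Preprint, arXiv:2610.01529.

\bibitem[CJLT26b]{CJLT2} L.~Chen, Y.~Jiang, H.~Liu, and L.~Tao. Revisiting the borderline between
visibility and invisibility in the Calder\'on problem. Preprint, arXiv:2612.17170.

\bibitem[DF90]{DF90} H.~Donnelly and C.~Fefferman. Nodal sets for eigenfunctions of the Laplacian
on surfaces. \emph{J. Amer. Math. Soc.}, 3:333--353, 1990.

\bibitem[Hab15]{H15} B.~Haberman. Uniqueness in Calder\'on's problem for conductivities with
unbounded gradient. \emph{Comm. Math. Phys.}, 340:639--659, 2015.

\bibitem[HT13]{HT13} B.~Haberman and D.~Tataru. Uniqueness in Calder\'on's problem with Lipschitz
conductivities. \emph{Duke Math. J.}, 162:497--516, 2013.

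\bibitem[HL13]{HL13} F.~R. Harvey and H.~B. Lawson. $p$-convexity, $p$-plurisubharmonicity and the
Levi problem. \emph{Indiana Univ. Math. J.}, 62:149--169, 2013.

\bibitem[Hay89]{Ha89} W.~K. Hayman. \emph{Subharmonic Functions, Volume 2}. Academic Press, 1989.

\bibitem[H\"or85]{Ho85} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential
Operators IV}. Springer, 1985.

\bibitem[JK85]{JK85} D.~Jerison and C.~E. Kenig. Unique continuation and absence of positive
eigenvalues for Schr\"odinger operators. \emph{Ann. of Math.}, 121:463--494, 1985.

\bibitem[KT01]{KT01} H.~Koch and D.~Tataru. Carleman estimates and unique continuation for
second-order elliptic equations with nonsmooth coefficients. \emph{Comm. Pure Appl. Math.},
54:339--360, 2001.

\bibitem[KT02]{KT02} H.~Koch and D.~Tataru. Sharp counterexamples in unique continuation for second
order elliptic equations. \emph{J. Reine Angew. Math.}, 542:133--146, 2002.

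\bibitem[Liu26]{L26} M.~Liu. Boundary measurements and unique continuation for scalar H\"older
conductivities. Preprint, arXiv:2612.10207.

\bibitem[Man94]{Ma94} J.~J. Manfredi. Weakly monotone functions. \emph{J. Geom. Anal.},
4:393--402, 1994.

\bibitem[Mil74]{M74} K.~Miller. Nonunique continuation for uniformly parabolic and elliptic
equations in self-adjoint divergence form with H\"older continuous coefficients. \emph{Arch.
Rational Mech. Anal.}, 54:105--117, 1974.

\bibitem[Saw84]{S84} E.~T. Sawyer. Unique continuation for Schr\"odinger operators in dimension
three or less. \emph{Ann. Inst. Fourier}, 34(3):189--200, 1984.

\bibitem[Sha26]{N26} \emph{Sharp nonuniqueness for Calder\'on's problem below $W^{1,2}$}.
Preprint, arXiv:2612.48640.

\bibitem[Wol92]{W92} T.~H. Wolff. A property of measures in $\R^N$ and an application to unique
continuation. \emph{Geom. Funct. Anal.}, 2:225--284, 1992.

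\end{thebibliography}

\end{document}
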